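# Varieties admitting a generically symplectic form: motivic volumes and derived equivalences

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ and $Y$ be smooth connected projective varieties over $\mathbb C$. An equivalence $\Phi\colon D^b(X)\to D^b(Y)$ is a Fourier–Mukai transform, and the Mukai vector of its kernel gives an isomorphism $\Phi^{\mathrm H}$ on rational cohomology. This isomorphism respects the difference $q-p$ of the Hodge types, but it usually mixes the degrees. Orlov predicted that the individual degrees can still be compared.

**Conjecture 1.1** (Orlov [Or]). *If $D^b(X)\simeq D^b(Y)$, then $\mathrm H^i(X;\mathbb Q)\cong \mathrm H^i(Y;\mathbb Q)$ as Hodge structures for all $i$.*

Orlov even expects the rational Chow motives to agree. Between these two statements lies an isomorphism $\mathfrak h(X)\cong\mathfrak h(Y)$ of rational motives modulo homological equivalence. The following results are known.

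1. Derived equivalent varieties of general type are K-equivalent [Ka], so Conjecture 1.1 holds for them by motivic integration.
2. The Hodge numbers are derived invariants up to dimension three [PS] and in dimension four [An].
3. Taelman [Ta] proved the conjecture for hyperkähler varieties. Maulik, Shen and Yin [MSY] compared the homological motives in the $K3^{[n]}$ case.
4. Leijnse [Le] proved the conjecture when $X$ and $Y$ are holomorphic symplectic and their LLV algebras have no simple factor of type $C_2$, $A_3$ or $D_4$. Some of the excluded cases, all symplectic fourfolds, and Enriques manifolds are also treated there.

Abuaf recently removed the condition on the LLV algebra.

**Theorem 1.2** ([Ab, Theorem 2]). *If $X$ is a direct factor of a smooth projective holomorphic symplectic variety and $D^b(X)\simeq D^b(Y)$, then $\mathfrak h(X)\cong\mathfrak h(Y)$, compatibly with cup products.*

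The arguments of [Ta], [Le] and [Ab] rely on the hard Lefschetz property of a symplectic form. They need a form that is nondegenerate everywhere, and hence a trivial canonical bundle.

### Main results

We show that nondegeneracy at a single point is enough.

**Theorem 1.3.** *Assume that $X$ has a holomorphic two-form which is nondegenerate at some point. If $D^b(X)\simeq D^b(Y)$, then $\mathfrak h(X)\cong\mathfrak h(Y)$. In particular, $\mathrm H^i(X;\mathbb Q)\cong\mathrm H^i(Y;\mathbb Q)$ as Hodge structures for all $i$.*

Nothing is assumed about $Y$. The hypothesis on $X$ is birationally invariant and allows every nonnegative Kodaira dimension. It holds for varieties with a dominant generically finite rational map to a symplectic variety, for resolutions of singular symplectic varieties, and for Hilbert schemes of points on surfaces with $p_g>0$.

The form may also have poles. For a section $s$ of a line bundle, let $X_s$ be the open set where $s\neq0$.

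**Theorem 1.4.** *Let $0\neq s\in \mathrm H^0(X,\omega_X^{m})$ for some integer $m\ne0$. Assume that $X_s$ carries a closed algebraic two-form $\sigma$ and algebraic one-forms $\theta_1,\dots,\theta_l$, with $l\ge0$, such that*
$$v\mapsto(\sigma(v,-),\theta_1(v),\dots,\theta_l(v))$$
*is injective on the tangent space at some point. If $D^b(X)\simeq D^b(Y)$, then $\mathfrak h(X)\cong\mathfrak h(Y)$.*

Theorem 1.3 is the case $s=\sigma^{\dim X/2}$. Theorem 1.4 also covers generically nondegenerate Poisson structures and all varieties in Theorem 1.2 (Corollary 7.1). We make no claim about cup products.

Our last result settles the question on canonical covers raised in the epilogue of [Le].

**Theorem 1.5.** *Assume that $\omega_X$ is torsion and that the canonical cover of $X$ is holomorphic symplectic. If $D^b(X)\simeq D^b(Y)$, then $\mathfrak h(X)\cong\mathfrak h(Y)$.*

The proof of Theorem 1.4 runs as follows. Over a dense open set, $\Phi$ is a family of equivalences between varieties with trivial canonical bundle. Each fibre has an abelian part, which may degenerate, and a symplectic part, which is isotrivial (Section 4). We compute the classes of $X$ and $Y$ by integrating the motivic volumes of the fibres over the arcs of the base (Section 6). The volume of a fibre is expressed through fixed loci in its symplectic part. Tate duality turns this expression into an average of twisted sectors of symplectic orbifolds, and we prove that those are derived invariants (Section 5), using a limit argument (Section 3).

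Several ideas are borrowed. The positivity in Lemma 3.1 is a variant of the argument behind [Ab, Theorem 1]. The study of canonical forms on the support of a kernel is due to Kawamata [Ka] and Toda [To], and our use of Rouquier's isomorphism follows [PS]. Groechenig, Wyss and Ziegler [GWZ] combined integration with gerbes and Tate duality for dual abelian fibrations, and Loeser and Wyss [LW] gave a motivic version.

## 2. Preliminaries

### 2.1. Motives

Let $\mathrm{Mot}$ be the category of homological motives over $\mathbb C$ with complex coefficients. Its Hom spaces are finite-dimensional, so the Krull–Schmidt theorem holds. The indecomposable objects therefore form a basis of $\mathcal R=K_0(\mathrm{Mot})\otimes\mathbb C$.

If $X$ and $Y$ have the same class in $\mathcal R$, then $\mathfrak h(X)\cong\mathfrak h(Y)$ over $\mathbb Q$. Indeed, bijectivity on cohomology is a Zariski-open condition, so there are rational morphisms in both directions with this property. Their composites are invertible by Cayley–Hamilton.

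Let $u$ be an automorphism of finite order of a quasi-projective variety $V$. Decompose the compactly supported motive of $V$ into eigenspaces $M_\zeta$ for $u$. The Grothendieck groups of geometric Voevodsky motives and of Chow motives agree [Bo], so we may put
$$\chi(V,u)=\sum_\zeta\zeta\,[M_\zeta]\in\mathcal R,\qquad \chi(V)=\chi(V,1).$$
This is additive and multiplicative, and connected components not preserved by $u$ contribute zero. For a finite group $G$ we have $\chi(V/G)=|G|^{-1}\sum_{u\in G}\chi(V,u)$. We write $\mathbb L$ for the class of the affine line.

The class $\chi(V)\mathbb L^{-i}$ involves only indecomposables with cohomology in degrees at most $2(\dim V-i)$. Hence $\chi$ extends to the dimensional completion of $K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$, with values in a completion into which $\mathcal R$ injects.

**Lemma 2.1.** *Let $U$ be a smooth variety, $\mathcal G\to U$ a smooth commutative group scheme with connected fibres, and $C$ a $\mathcal G$-torsor with a section. Let a finite cyclic group $\langle u\rangle$ act compatibly on $U$, $\mathcal G$ and $C$. Over every sufficiently small invariant dense open subset of $U$ we have $\chi(C,u)=\chi(\mathcal G,u)$.*

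*Proof.* Let $x_0$ be the section and $m$ the order of $u$. The map $C\to\mathcal G$ given by $x\mapsto\sum_{j=1}^{m}(x-u^jx_0)$ is equivariant. Up to translations it is multiplication by $m$. It is finite étale after shrinking $U$, and it induces an isomorphism of motives by [AHP, Theorem 3.3]. ∎

### 2.2. Hochschild cohomology

For $V$ smooth and projective, write $\mathrm H(V)=\mathrm H^\bullet(V;\mathbb C)$. We use the Todd-corrected Hochschild–Kostant–Rosenberg isomorphisms. A Fourier–Mukai functor then acts on $\mathrm{HH}_\bullet(V)=\mathrm H(V)$ by its cohomological transform [MS, Theorem 1.2]. Moreover, $\mathrm{HH}^i(V)=\bigoplus_{a+b=i}\mathrm H^b(V,\wedge^aT_V)$ acts by contraction [CRV, Theorem 1.4].

Let $\mathfrak a^i(V)\subseteq\operatorname{End}\mathrm H(V)$ be the image of $\mathrm{HH}^i(V)$. It is a graded subspace with degrees $-i,-i+2,\dots,i$. Its part of degree $i$ is $\mathrm H^i(\mathcal O_V)$, acting by cup product. Equivalences preserve these subspaces. In particular, so does the commutator with a divisor class.

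Let a finite group $G$ act on a smooth projective variety $Z$. Restrict to $Z^g$, take the $\zeta$-eigensheaves of $g$, and add the induced maps with weights $\zeta$. This gives Baranovsky's isomorphism
$$\mathrm{HH}_\bullet([Z/G])\cong\Bigl(\bigoplus_{g\in G}\mathrm H(Z^g)\Bigr)^G.\tag{2.1}$$
The same formula holds for every additive invariant with values in a $\mathbb C$-linear category [TV, Corollary 1.6(ii)]. Applying it to the universal one shows that the inverse of (2.1) is also a linear combination of maps induced by Fourier–Mukai functors. The restriction functors are $\mathcal O_Z$-linear, so $\mathrm H^2(\mathcal O_Z)^G\subseteq\mathrm{HH}^2([Z/G])$ acts on the right side by cup product.

### 2.3. Varieties with trivial canonical bundle

Let $F$ be smooth and projective with trivial canonical bundle. We recall some consequences of the Beauville–Bogomolov decomposition [Be]. The group $A=\operatorname{Aut}^0(F)$ is an abelian variety, and $A\to\operatorname{Alb}(F)$ is an isogeny, say with kernel $\Delta$. An Albanese fibre $Z$ is smooth and connected with trivial canonical bundle. The group $\Delta$ acts faithfully on $Z$, and
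$$F=(A\times Z)/\Delta,\qquad \mathrm H(F)=\mathrm H(A)\otimes\mathrm H(Z)^\Delta,\qquad \mathrm H^1(Z;\mathbb C)^\Delta=\mathrm H^0(T_Z)^\Delta=0.\tag{2.2}$$
Put $V_F=\mathrm H^2(\mathcal O_Z)^\Delta$, so that $\mathrm H^2(\mathcal O_F)=\mathrm H^2(\mathcal O_A)\oplus V_F$. Contraction into a volume form shows that $\mathrm{HH}^i(F)\to\mathfrak a^i(F)$ is bijective.

### 2.4. Motivic volumes

Let $k\supseteq\mathbb C$ be a field, and put $O=k[[\varpi]]$ and $K=k((\varpi))$. A smooth proper $K$-variety $F$ of dimension $d$ with a volume form $\omega$ has the volume [LS]
$$\int_F|\omega|=\mathbb L^{-d}\sum_C[C]\,\mathbb L^{-\operatorname{ord}_C\omega}\in K_0(\mathrm{Var}_k)[\mathbb L^{-1}].\tag{2.3}$$
Here $C$ runs through the components of the special fibre of a weak Néron model. The volume is also the integral of $\mathbb L^{-\operatorname{ord}\omega}$ over the arcs of any proper model.

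In (2.3) one may use any smooth quasi-projective $O$-scheme $\mathcal V$ with an étale map $\mathcal V_K\to F$ such that $\mathcal V(k'[[\varpi]])\to F(k'((\varpi)))$ is bijective for all extensions $k'/k$. To see this, smoothen the closure of the graph in the product of $\mathcal V$ with a weak Néron model. Then apply the change of variables formula [CNS, Chapter 6] to both projections.

We also need the following standard density formula. We write $J_N$ for the scheme of $N$-jets.

**Lemma 2.2.** *Let $\hat f\colon\hat X\to\bar B$ be a morphism of smooth projective varieties which is smooth of relative dimension $d$ outside a divisor $D\subset\bar B$. Let $\omega$ be a rational top form on $\hat X$ whose divisor lies over $D$. Fix $e\ge0$, and let $N$ be large in terms of $e$. Take an arc $\gamma\in\bar B(O)$ with $\operatorname{ord}_D\gamma=e$, and a local generator $\xi$ of $\omega_{\bar B}$ along $\gamma$. Let $F$ be the fibre over the generic point of $\gamma$. Then*
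$$\sum_a\bigl[\{x\in J_N(\hat X):\hat f(x)\equiv\gamma,\ \operatorname{ord}_x\omega=a\}\bigr]\,\mathbb L^{-a}=\mathbb L^{(N+1)d}\int_F|\omega/\xi|.$$

*Proof.* The orders of the zeros and poles of $\omega$, and the order $j$ of the maximal minors of $d\hat f$, are bounded in terms of $e$. Take $N$ larger than twice these bounds. By Hensel's lemma, the $(N-j)$-truncation of any $x$ on the left lifts to an arc over $\gamma$.

The $N$-jets over $\gamma$ with this truncation form the kernel of $d\hat f$ on $(O/\varpi^j)^{\dim\hat X}$. By the elementary divisor theorem this is an affine space of dimension $jd+j$. So the jets with given $(a,j)$ have class $\mathbb L^{(N+1)d+j}$ times the measure of the corresponding set of arcs over $\gamma$. On these arcs $\omega/\xi$ has order $a-j$. ∎

### 2.5. Tate duality

A field $k\supseteq\mathbb C$ is *pseudo-finite* if $\operatorname{Gal}(k)\cong\hat{\mathbb Z}$ and every geometrically integral $k$-variety has a rational point. In that case $\operatorname{Gal}(K)\cong\hat{\mathbb Z}^2$, and $\operatorname{Br}(K)=\mathrm H^2(\hat{\mathbb Z}^2,\mu_\infty)\cong\mu_\infty$.

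Given a finite Galois extension $k'/k$ and an element of its group, there is a pseudo-finite extension of $k$ whose absolute Galois group has a generator restricting to that element [FJ, Theorem 23.1.1].

**Lemma 2.3.** *Let $k$ be pseudo-finite and let $A$ be an abelian variety over $K$. Then the Tate pairing $\mathrm H^1(K,A)\times\hat A(K)\to\operatorname{Br}(K)$ has trivial left kernel.*

*Proof.* The usual counting argument applies. We first show that $|A(K)/m|=|A(K)[m]|$. The Néron model filters $A(K)$, with graded pieces a uniquely divisible group, a finite group, and $\mathcal G(k)$ for a connected commutative algebraic group $\mathcal G$. Since $\mathrm H^1(k,\mathcal G)=0$, we have $\mathcal G(k)/m=\mathrm H^1(\hat{\mathbb Z},\mathcal G[m])$, which has the same order as $\mathcal G(k)[m]$. The equality follows, and it holds for $\hat A$ too.

The group $\hat{\mathbb Z}^2$ satisfies Poincaré duality and has trivial Euler characteristic. So $\mathrm H^1(K,A[m])$ and $\mathrm H^1(K,\hat A[m])$ are dual groups of order $|A(K)[m]|\cdot|\hat A(K)[m]|$. The Kummer images of $A(K)/m$ and $\hat A(K)/m$ are orthogonal, and by the count they are exact annihilators. Every class in $\mathrm H^1(K,A)$ comes from some $\mathrm H^1(K,A[m])$, which gives the lemma. ∎

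## 3. Limits of derived equivalences

In this section we compose an equivalence with large powers of a line bundle. We then give a criterion which turns the resulting limits into isomorphisms of motives.

### 3.1. The limit of $\mathrm H^i(\mathcal O)$

Let $V$ be smooth and projective, let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of an ample class, and let $i\in\{1,2\}$. We write $\mathbf i=\sqrt{-1}$. Call $x\in\mathfrak a^i(V)$ *null* if $x\bar x=(-1)^i\bar xx$, where $\bar x$ is the complex conjugate operator.

**Lemma 3.1.** *Let $y\in\mathfrak a^i(V)$ have no component of degree $i$. If $x=\operatorname{Ad}(\exp\mathbf ie)\,y$ is null, then $y=0$.*

*Proof.* The space $\mathfrak a^i(V)$ is stable under $\operatorname{ad}e$ and $\operatorname{ad}h$. So the $\mathfrak{sl}_2$-module it generates has weights among $-i,-i+2,\dots,i$. Put $k=\mathbf i(f-e)$. In every representation, $\exp(\mathbf ie)$ maps the span of the $h$-weights $\le j$ onto the span of the $k$-weights $\le j$, as one checks on the standard representation. Thus the decomposition of $x$ into $\operatorname{ad}k$-weights is $x=x_{-1}$ if $i=1$, and $x=x_0+x_{-2}$ if $i=2$.

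For $a$ of degree $j$, put $Q(a,b)=(-1)^{j(j-1)/2}\int_Vab$. On differential forms, wedging with a one-form and contracting with a vector are self-adjoint for $Q$. Hence $Q(xa,b)=(-1)^{i(i-1)/2}Q(a,xb)$.

Let $C$ be the Weil operator and let $w=\exp(\frac\pi2(e-f))=\mathbf i^k$. By the Hodge–Riemann relations, $Q(Ca,w\bar b)$ is a positive definite Hermitian form, for which $e^*=f$ and so $k^*=k$. Since $CxC^{-1}$ is a scalar multiple of $x$, we get
$$\bar x=\varepsilon\,wx^*w^{-1}=\varepsilon\sum_j\mathbf i^{-j}x_j^*$$
for some $\varepsilon\neq0$. Therefore
$$\operatorname{tr}(x\bar x)=\varepsilon\sum_j\mathbf i^{-j}\|x_j\|^2,\qquad \operatorname{tr}([k,x]\bar x)=\varepsilon\sum_jj\,\mathbf i^{-j}\|x_j\|^2.$$
The first trace vanishes, because $x$ is nilpotent and commutes with $\bar x$ up to sign. This settles $i=1$. For $i=2$ the second trace equals $\operatorname{tr}(k[x,\bar x])=0$. So $x_{-2}=0$, and then $x_0=0$. ∎

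**Proposition 3.2.** *Let $\Phi\colon D^b(V)\to D^b(V')$ be an equivalence, let $L'$ be ample on $V'$, and put $\Phi_t=L'^{\,t}\otimes\Phi(-)$. For $i=1,2$ we have, in the Grassmannian of $\mathfrak a^i(V')$,*
$$\lim_{t\to\infty}\operatorname{Ad}(\Phi_t^{\mathrm H})\,\mathrm H^i(\mathcal O_V)=\mathrm H^i(\mathcal O_{V'}).$$

*Proof.* Use the triple of $c_1(L')$. The operator $\operatorname{Ad}(\Phi^{\mathrm H}_t)$ is polynomial in $t$, so the limit $E$ exists and is stable under $\operatorname{ad}e$. Cup products with classes in $\mathrm H^i(\mathcal O_V)$ are null. Nullity is a closed condition, preserved under conjugation by real operators. So all elements of $E$ are null.

Let $E_0$ be the limit of $\operatorname{Ad}(\lambda^h)E$ as $\lambda\to0^+$. It is spanned by the components of lowest degree of the elements of $E$. It is again stable under $\operatorname{ad}e$ and consists of null elements. By Lemma 3.1 it contains no nonzero element of degree less than $i$. Hence $E\subseteq\mathrm H^i(\mathcal O_{V'})$. The same argument for $\Phi^{-1}$ shows that the dimensions agree. ∎

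**Corollary 3.3.** *Let $\Phi\colon D^b(F)\to D^b(F')$ be an equivalence of varieties with trivial canonical bundle, and write $F'=(A'\times Z')/\Delta'$ as in (2.2). Let $L'$ be the pullback to $F'$ of an ample line bundle on $Z'/\Delta'$. Then $(L'^{\,t}\otimes\Phi)(V_F)$ tends to $V_{F'}$ in the Grassmannian of $\mathrm{HH}^2(F')$.*

*Proof.* Let $\mathfrak z$ be the commutant of $\mathfrak a^1+\overline{\mathfrak a^1}$. It is preserved by all equivalences, and $V_F=\mathrm H^2(\mathcal O_F)\cap\mathfrak z$ by (2.2).

Let $M$ be the pullback of an ample bundle on $\operatorname{Alb}(F')$. Then $L'\otimes M$ is ample. The class $c_1(M)$ is a sum of products of classes of degree one, so it commutes with $\mathfrak z$. Replacing $L'$ by $L'\otimes M$ therefore does not change our subspaces. By Proposition 3.2 their limit lies in $\mathrm H^2(\mathcal O_{F'})\cap\mathfrak z=V_{F'}$. The dimensions agree by symmetry. ∎

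These limits are values at infinity of morphisms from $\mathbb A^1$ to a Grassmannian. By the Lefschetz principle, both statements therefore hold in $\mathrm{HH}^i$ for varieties with trivial canonical bundle over any algebraically closed field of characteristic zero.

### 3.2. From limits to isomorphisms

For $M,M'\in\mathrm{Mot}$, a *correspondence* $\mathrm H(M)\to\mathrm H(M')$ is a map induced by an element of $\bigoplus_j\operatorname{Hom}(M,M'(j))$. It preserves $q-p$.

An endomorphism $x$ of $\mathrm H(M)$ of bidegree $(0,2)$ is *$r$-Lefschetz* if $x^j\colon\mathrm H^{p,r-j}\to\mathrm H^{p,r+j}$ is bijective for all $p$ and all $j\geq0$. The basic example is the conjugate of a symplectic form $\sigma$ in dimension $2r$, since $\sigma^j\colon\Omega^{r-j}\to\Omega^{r+j}$ is an isomorphism.

**Proposition 3.4.** *Let $V$ and $V'$ be vector spaces of endomorphisms of bidegree $(0,2)$ of $\mathrm H(M)$ and $\mathrm H(M')$, each containing an $r$-Lefschetz element. Suppose that there are bijective correspondences $\Phi_t\colon\mathrm H(M)\to\mathrm H(M')$, for $t\in\mathbb N$, such that every element of $V'$ is a limit of elements $\Phi_tx_t\Phi_t^{-1}$ with $x_t\in V$. Suppose that there are correspondences $\Psi_t$ in the other direction with the analogous property. Then $M\cong M'$.*

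*If a finite group acts on $M$ and $M'$ and commutes with all $\Phi_t$ and $\Psi_t$, the isomorphism can be chosen equivariant.*

*Proof.* The $r$-Lefschetz elements are dense in $V$. They all have the same Jordan type, and their monodromy filtration is the filtration by the second Hodge index.

Fix an $r$-Lefschetz element $x'\in V'$, and choose $r$-Lefschetz elements $x_t\in V$ with $y_t=\Phi_tx_t\Phi_t^{-1}\to x'$. Then $\operatorname{rk}x'^j\le\operatorname{rk}x_t^j$ for all $j$, and by symmetry equality holds. So the $y_t$ lie in the conjugacy class of $x'$, and we can write $y_t=n_tx'n_t^{-1}$ with $n_t\to1$. Hence the image under $\Phi_t$ of the filtration by the second Hodge index tends to the same filtration on $\mathrm H(M')$. As $\Phi_t$ preserves $q-p$, we obtain $\Phi_t\mathrm H^{\ge i}(M)\to\mathrm H^{\ge i}(M')$ for all $i$. The same holds for $\Psi_t$.

Put $\mathrm H=\mathrm H(M)\oplus\mathrm H(M')$. For large $t$, the correspondence $\rho=\left(\begin{smallmatrix}0&\Psi_t\\ \Phi_t&0\end{smallmatrix}\right)$ therefore satisfies $\mathrm H=\rho\mathrm H^{\ge i}\oplus\mathrm H^{<i}$ for all $i$. We now perform Gaussian elimination inside the graded algebra $R$ of correspondences on $\mathrm H$; compare [CGP, Proposition 2.1.8].

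We claim that the map $R_{<0}\to R/R_{\ge0}$ given by $a\mapsto a\rho$ is injective. Suppose that $a\rho\in R_{\ge0}$, and assume inductively that $a$ kills $\mathrm H^{<i}$. Then $a\mathrm H^i\subseteq a\rho\mathrm H^{\ge i}\subseteq\mathrm H^{\geq i}$. Since $a$ lowers degrees, $a\mathrm H^i=0$. This proves the claim.

By counting dimensions, there is a unique $a\in R_{<0}$ with $(1+a)\rho\in R_{\ge0}$. By uniqueness, $a$ commutes with $\operatorname{diag}(1,-1)$ and with the finite group. The map $(1+a)\rho$ is bijective and triangular, so its part of degree zero is bijective. That part consists of equivariant morphisms $M\to M'$ and $M'\to M$. They are isomorphisms by Cayley–Hamilton. ∎

## 4. The fibration attached to a derived equivalence

Fix an equivalence $\Phi\colon D^b(X)\to D^b(Y)$ with kernel $P$, and let $W\subseteq X\times Y$ be the support of $P$. Both projections of $W$ are surjective. Their fibres are connected, being supports of simple objects.

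### 4.1. Construction

Call two points of $X$ equivalent if they are joined by a chain of fibres of $W\to Y$. By Campana's quotient theorem ([Ca], [Ko, Theorem IV.4.16]), there are a dense open $X^\circ\subseteq X$ and a proper morphism $f\colon X^\circ\to B$ whose fibres are equivalence classes. We shrink $B$ whenever convenient. In particular, we take $B$ smooth and affine and $f$ smooth.

Every fibre of $W\to Y$ is contained in $X^\circ$ or disjoint from it. Let $Y^\circ\subseteq Y$ be the open set where the first case occurs.

**Lemma 4.1.** *After shrinking $B$, there is a smooth projective morphism $f'\colon Y^\circ\to B$ with connected fibres such that $P|_{X^\circ\times Y^\circ}$ is the pushforward of a perfect complex on $X^\circ\times_BY^\circ$. This complex defines an equivalence after every base change on $B$.*

*Proof.* The inverse kernel also has support $W$, so $P^\circ=P|_{X^\circ\times Y^\circ}$ is an invertible kernel. Hence it has no negative self-extensions, and
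$$\mathcal O(Y^\circ)=\operatorname{End}(P^\circ)=\mathcal O(X^\circ)=\mathcal O(B).$$
This defines $f'$ and shows that $P^\circ$ is supported on $X^\circ\times_BY^\circ$. The support is proper over $B$ and surjects onto $Y^\circ$, so $f'$ is proper. Its fibres are connected since $f'_*\mathcal O=\mathcal O_B$, and it is smooth after shrinking.

The map $\mathcal O(B)=\tau_{\le0}\operatorname{REnd}(P^\circ)\to\operatorname{REnd}(P^\circ)$ is a map of dg algebras over $\mathcal O(B\times B)$. It makes $P^\circ$ a module over $\mathcal O(B)$, that is, a complex on the fibre product. The equivalence is thus $B$-linear, and it remains an equivalence after base change. ∎

Since $\Phi$ commutes with the Serre functors, there is an isomorphism $\iota\colon P\otimes\omega_X\cong P\otimes\omega_Y$. A section $s$ of $\omega_X^m$ over $X$ or $X^\circ$ then gives a map $P\to P\otimes\omega_Y^m$, which is multiplication by a unique section $s'$ of $\omega_Y^m$ over $Y$ or $Y^\circ$. For $(x,y)\in W$ we have $s(x)=0$ if and only if $s'(y)=0$. In particular, $X_s$ is a union of equivalence classes.

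**Lemma 4.2.** *Let $\omega$ be a volume form on $X^\circ$, and let $\omega'$ be the corresponding volume form on $Y^\circ$.*

1. *Let $K=k((\varpi))$, and let $x\in X^\circ(\bar K)$ and $y\in Y^\circ(\bar K)$ satisfy $f(x)=f'(y)$. Then the order of $\omega$ at $x$, measured in $\omega_X$, equals the order of $\omega'$ at $y$, measured in $\omega_Y$.*
2. *Fix Hermitian metrics on $\omega_X$ and $\omega_Y$. Then $\|\omega(x)\|/\|\omega'(y)\|$ is bounded above and away from zero on $X^\circ\times_BY^\circ$.*

*Proof.* Let $R$ be a discrete valuation ring, and let $\operatorname{Spec}R\to W$ send the generic point into $X^\circ\times Y^\circ$. Some cohomology module of the derived pullback of $P$ has positive rank. On its torsion-free quotient, $\iota$ induces an isomorphism which generically is the scalar $\omega'/\omega$. So this scalar is a unit.

This proves (1) for points of $W$. It also shows that $\omega'/\omega$ has no zeros or poles on the normalization of any component of $W$ meeting $X^\circ\times Y^\circ$. Compactness then gives (2) for points of $W$.

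Finally, the pairs joined by a $W$-chain of length at most $j$ form a closed subset of $X^\circ\times_BY^\circ$. These subsets increase and cover all complex points, so one of them is everything. Both statements follow by passing along chains of bounded length. ∎

### 4.2. The condition on the fibres

Let $F$ and $F'$ be corresponding general fibres of $f$ and $f'$. We will require the following:

> $(*)$ The canonical bundle of $F$ is trivial, and some holomorphic two-form on $X$ is nondegenerate on the Albanese fibres of $F$.

For example, $(*)$ holds whenever $F$ is an abelian variety. The most general form of our result is the following.

**Theorem 4.3.** *If $\Phi$ satisfies $(*)$, then $\mathfrak h(X)\cong\mathfrak h(Y)$.*

Its proof is completed in Section 6. We first deduce the main theorems from it.

*Proof of Theorems 1.3 and 1.4.* It suffices to verify $(*)$ under the hypotheses of Theorem 1.4. As $X_s$ is a union of classes, we may assume that $X^\circ\subseteq X_s$. Then $\omega_F$ is torsion. So $F$ has a Ricci-flat Kähler metric, for which all holomorphic tensors are parallel [Be]. In particular $\mathcal N=\ker(\sigma|_F)$ is a parallel direct summand of $T_F$.

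The forms $\sigma,\theta_1,\dots,\theta_l$ give a generically injective map from $\mathcal N$ to the trivial bundle $N_{F/X}^*\oplus\mathcal O_F^l$. Its components are parallel sections which span $\mathcal N^*$. Hence $\mathcal N$ is trivial. Since $T_F/\mathcal N$ is a symplectic bundle, $\omega_F$ is trivial.

By (2.2), the pullback of $\sigma|_F$ to $A\times Z$ has the form $\sigma_A+\sigma_Z$. The bundle $\mathcal N$ is spanned by global vector fields, so it is tangent to $A$. Thus $\sigma_Z$ is nondegenerate.

Because $\sigma$ is closed, the class of $\sigma|_F$ is invariant under $\pi_1(B)$. By the global invariant cycle theorem [De, Théorème 4.1.1], it is the restriction of a holomorphic two-form on $X$. ∎

From now until the end of Section 6 we assume $(*)$.

**Lemma 4.4.** *Condition $(*)$ also holds for $Y$ and $F'$, and $h^{0,1}(F)=h^{0,1}(F')$.*

*Proof.* The varieties $F$ and $F'$ are derived equivalent, so $\omega_{F'}$ is trivial. By Proposition 3.2 they have the same irregularity $q$. Write $\dim F=q+2r$.

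Let $I\subseteq\mathrm H^2(\mathcal O_F)$ and $I'\subseteq\mathrm H^2(\mathcal O_{F'})$ consist of the monodromy invariant classes. By (2.2) and the global invariant cycle theorem, the second part of $(*)$ says that $\mathrm H^1(\mathcal O_F)^q\cdot I^r\ne0$.

Apply Proposition 3.2 in both directions, using ample bundles restricted from $X$ and $Y$. All transforms involved commute with the monodromy. So the transports of $I$ tend to a subspace of $I'$, and conversely. By dimension, the limits are all of $I'$ and $I$. If $\mathrm H^1(\mathcal O_{F'})^q\cdot I'^{\,r}$ were zero, we could pass to the limit in this identity of operators and obtain $\mathrm H^1(\mathcal O_F)^q\cdot I^r=0$. ∎

### 4.3. The abelian part

Let $A\to B$ be the abelian scheme with fibres $\operatorname{Aut}^0(F)$. Let $T$ and $T'$ be the relative Albanese torsors of $X^\circ$ and $Y^\circ$. We construct these at the generic point and spread them out. From now on $P$ denotes the relative kernel.

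**Lemma 4.5.** *After precomposing $\Phi$ with a line bundle twist and shrinking $B$, the following holds. The group $A$ acts on $Y^\circ$ through a fibrewise isogeny onto $\operatorname{Aut}^0(F')$. Moreover, there is a line bundle $\mathcal L$ on $A\times_BT'$ such that, for the diagonal action,*
$$\mathrm{act}^*P\cong P\otimes\mathcal L\quad\text{on }A\times_BX^\circ\times_BY^\circ.\tag{4.1}$$

*Proof.* We work on the generic fibre. The subspace $\operatorname{Lie}A\subseteq\mathrm{HH}^1(F)$ is complementary to $\mathrm H^1(\mathcal O_F)$. Apply Proposition 3.2 to $\Phi^{-1}$. After twisting by a power of an ample bundle on $X$, we get $\Phi(\operatorname{Lie}A)\cap\mathrm H^1(\mathcal O_{F'})=0$. The twist does not change $W$.

By Rouquier's theorem [Ro, Théorème 4.18], conjugation by $\Phi$ identifies the groups $\operatorname{Aut}^0\times\operatorname{Pic}^0$ of $F$ and $F'$. Conjugating the family of translations by $A$ thus gives a complex on $A\times F'\times F'$ which is fibrewise a line bundle on a graph. It is therefore a line bundle on the graph of an action of $A$ on $F'$.

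This gives (4.1) with a line bundle $\mathcal L$ on $A\times F'$ which is fibrewise in $\operatorname{Pic}^0(F')$. Such a bundle is trivial on the Albanese fibres, so it descends to $A\times T'$. By our choice of twist, $A\to\operatorname{Aut}^0(F')$ is injective on Lie algebras. It is an isogeny by Lemma 4.4. ∎

### 4.4. The symplectic part

Let $\Delta$ and $\Delta'$ now be the kernels of the actions of $A$ on $T$ and $T'$. The group $\Delta'$ need not act faithfully on the Albanese fibres of $F'$.

**Lemma 4.6.** *After shrinking $B$, there are a finite étale Galois cover $\tilde B\to B$ with group $\Gamma_B$, an extension $G_B$ of $\Gamma_B$ by $\Delta$, and a complex projective symplectic variety $(Z,\sigma_Z)$ with a symplectic action of $G_B$, such that*
$$X^\circ=(A_{\tilde B}\times Z)/G_B,\qquad T=A_{\tilde B}/G_B.$$
*Here $G_B$ acts on $A_{\tilde B}$ by the Galois action followed by translations. The same holds for $Y^\circ$, with the same $A$ and $\tilde B$, and with data $G'_B,\Delta',Z',\sigma_{Z'}$.*

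*Proof.* Choose $\tilde B$ such that $\Delta$ is constant, $T$ has a section $o$, and all conjugates of $o$ lie in its orbit under $A(\tilde B)$. Let $G_B$ be the stabilizer of $o$ in $A(\tilde B)\rtimes\Gamma_B$. Let $\mathcal Z\to\tilde B$ be the family of Albanese fibres over $o$. Then $X^\circ=(A_{\tilde B}\times_{\tilde B}\mathcal Z)/G_B$.

Take a two-form $\sigma$ as in $(*)$. The $\sigma$-orthogonal complement of the fibres splits the tangent sequence of $\mathcal Z\to\tilde B$. Averaging makes this splitting $\Delta$-equivariant. By integrating lifts of vector fields, we see that all fibres are $\Delta$-equivariantly isomorphic to one variety $Z$. The scheme of such isomorphisms has countably many components, so one of them dominates $\tilde B$. After shrinking $B$ and enlarging the cover, we get $\mathcal Z=Z\times\tilde B$ equivariantly for $\Delta$.

An element of $G_B$ now gives a map from $\tilde B$ to a coset of the centralizer of $\Delta$ in $\operatorname{Aut}(Z)$. This centralizer is discrete by (2.2), so the map is constant. Thus $G_B$ acts on $Z$.

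The pullback of $\sigma$ to $A_{\tilde B}\times Z$ is closed and $G_B$-invariant. Hence it has the same restriction $\sigma_Z$ to all slices $\{a\}\times Z$, and $\sigma_Z$ is invariant. By Lemmas 4.4 and 4.5, the same proof applies to $Y^\circ$. ∎

Both $Z$ and $Z'$ have dimension $2r$. Choose a volume form $\omega$ on $X^\circ$, with corresponding form $\omega'$ on $Y^\circ$. Their pullbacks to the covers in Lemma 4.6 have the form $\eta\wedge\sigma_Z^r$ and $\eta'\wedge\sigma_{Z'}^r$. Volume forms on an abelian scheme are invariant under translation by sections, so $\eta$ and $\eta'$ descend to volume forms on $A$.

**Lemma 4.7.** *The unit $c=\eta'/\eta\in\mathcal O(B)^\times$ is constant.*

*Proof.* Up to a positive constant, we have $f'_*|\omega'|^2=|c|^2f_*|\omega|^2$ as measures on $B(\mathbb C)$. The measures $|\omega|^2/\|\omega\|^2$ and $|\omega'|^2/\|\omega'\|^2$ are smooth positive volume forms on $X$ and $Y$. Lemma 4.2(2) gives
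$$\int_X|f^*c|^2\frac{|\omega|^2}{\|\omega\|^2}\le\mathrm{const}\cdot\int_Y\frac{|\omega'|^2}{\|\omega'\|^2}<\infty.$$
A square-integrable rational function on $X$ has no poles, so it is constant. ∎

## 5. Comparison of the twisted sectors

In this section we compare the fixed loci in $Z$ and $Z'$. We work with the following data.

**Setup 5.1.** Let $k\supseteq\mathbb C$ be pseudo-finite, let $K=k((\varpi))$, and let $b\in B(K)$. Let $(\tau,\varphi)$ be a basis of $\operatorname{Gal}(K)\cong\hat{\mathbb Z}^2$ in which $\tau$ generates the inertia group. Write $F,F',A,T,T'$ for the fibres over $b$. Lift $b$ to $\tilde B(\bar K)$ and put $\Pi=G_B\times_{\Gamma_B}\operatorname{Gal}(K)$. Then
$$\mathcal S:=[F/A]=[Z_{\bar K}/\Pi],\qquad \mathcal B:=[T/A]=[\operatorname{Spec}\bar K/\Pi].$$
Let $\Sigma$ be the finite set of commuting pairs $(g,u)\in\Pi^2$ lying over $(\tau,\varphi)$. Such a pair splits $\Pi\to\operatorname{Gal}(K)$. It therefore defines a $K$-point of $\mathcal B$, and hence an $A$-torsor $A_{g,u}$. Put
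$$z(g,u)=\sum_c\chi(Z^g_c,u)\,\mathbb L^{c/2}\in\mathcal R,$$
where $Z^g_c$ is the part of $Z^g$ of codimension $c$. This part is symplectic, so $c$ is even. Primes denote the same objects for $F'$.

**Proposition 5.2.** *In Setup 5.1 we have*
$$\frac1{|\Delta|}\sum_{\substack{(g,u)\in\Sigma\\A_{g,u}\ \mathrm{trivial}}}z(g,u)=\frac1{|\Delta'|}\sum_{\substack{(g,u)\in\Sigma'\\A_{g,u}\ \mathrm{trivial}}}z'(g,u).$$

We will deduce this from identities involving gerbes. A $\mathbb G_m$-gerbe $\alpha$ on $\mathcal B$ has a class in $\mathrm H^2(\Pi,\bar K^\times)=\mathrm H^2(\Pi,\mu_\infty)$. So it comes from a central extension of a finite quotient of $\Pi$ by some $\mu_N$, and twisted sheaves on $\mathcal S$ are equivariant sheaves of weight one. The value $\alpha(g,u)\in\operatorname{Br}(K)=\mu_\infty$ is the commutator of lifts of $g$ and $u$. We fix the order in this commutator so that the trace formula in Lemma 5.6 holds as written; the choice does not affect the argument.

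### 5.1. Descending the equivalence

**Lemma 5.3.** *There is a gerbe $\kappa$ on $\mathcal B'$, trivial on $T'$, such that $P$ induces an equivalence $D^b(\mathcal S,\beta)\simeq D^b(\mathcal S',\beta\kappa)$ for every gerbe $\beta$ on the classifying stack $\mathrm BA$.*

*Proof.* Let $\mathcal L_1,\mathcal L_2$ be line bundles on $S\times F'$, for a $K$-variety $S$. Since $P$ is invertible, there are no negative extensions from $P\otimes\mathcal L_1$ to $P\otimes\mathcal L_2$, and the homomorphisms are those from $\mathcal L_1$ to $\mathcal L_2$.

Comparing the pullbacks of (4.1) to $A\times A$ thus gives $\mathcal L$ a multiplicative structure over the groupoid $A\times T'\rightrightarrows T'$. It is associative by uniqueness. This defines $\kappa$, and $P$ descends to a $\kappa$-twisted perfect complex on $[(F\times F')/A]=\mathcal S\times_{\mathrm BA}\mathcal S'$.

The corresponding relative Fourier–Mukai functor can be twisted by any gerbe on $\mathrm BA$. It is an equivalence, because it becomes one over the smooth cover $\operatorname{Spec}K\to\mathrm BA$. ∎

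Fix $\beta$, and denote this equivalence again by $\Phi$. Its absolute kernel $\mathcal Q$ is obtained by pushing forward along the proper map $\mathcal S\times_{\mathrm BA}\mathcal S'\to\mathcal S\times\mathcal S'$. Let $L$ and $L'$ be pullbacks of ample bundles on $Z/G_B$ and $Z'/G_B'$.

**Lemma 5.4.** *Over $\bar K$, the spaces $(L'^{\,t}\otimes\Phi)(\mathrm H^2(\mathcal O_{\mathcal S}))$ tend to $\mathrm H^2(\mathcal O_{\mathcal S'})$ in $\mathrm{HH}^2(\mathcal S',\beta\kappa)$. The analogous statement holds for $\Phi^{-1}$ and $L$.*

*Proof.* Let $E$ be the second self-extension group of the identity kernel on $\mathcal S\times_{\mathrm BA}\mathcal S$, and define $E'$ likewise with the twist. Pullback and pushforward give maps
$$\mathrm{HH}^2(F)\longleftarrow E\longrightarrow\mathrm{HH}^2(\mathcal S,\beta).$$
They are compatible with equivalences over $\mathrm BA$, such as $\Phi$, $L$ and $L'$. They are also compatible with the natural maps from $\mathrm H^2(\mathcal O_{\mathcal S})=V_F$. By Corollary 3.3 it suffices to show that the left map is injective. The same then follows for $E'$ by transport along $\Phi$.

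Use the Leray spectral sequence with terms $\mathrm H^a(\mathrm BA,\mathrm{HH}^b(F))$. Representations of $A$ are trivial, and $\mathrm H^1(\mathrm BA,\mathcal O)=\operatorname{Hom}(A,\mathbb G_a)=0$. So the kernel is the image of $\mathrm H^2(\mathrm BA,\mathcal O)$. This lies in the image of $V_F$, which injects into $\mathrm{HH}^2(F)$. Hence the kernel is zero. ∎

### 5.2. The kernel is constant

Let $\tilde\Pi$ and $\tilde\Pi'$ be central extensions by $\mu_N$ representing $\beta$ and $\beta\kappa$. Put $J=\tilde\Pi\times_{\operatorname{Gal}(K)}\tilde\Pi'$, and let $J_0$ be the finite kernel of $J\to\operatorname{Gal}(K)$. Then $\mathcal Q$ is a complex on $(Z\times Z')_{\bar K}$ with a continuous semilinear action of $J$.

**Lemma 5.5.** *There is a complex $\mathcal Q_0$ on the complex variety $Z\times Z'$, equivariant for a finite quotient of $J$, with $\mathcal Q\cong\mathcal Q_0\otimes_{\mathbb C}\bar K$ equivariantly.*

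*Proof.* The $J_0$-equivariant self-extensions of $\mathcal Q$ are those of the identity kernel of $(\mathcal S_{\bar K},\beta)$. They are the $\Delta$-invariants in
$$\bigoplus_{\delta\in\Delta}\operatorname{Ext}^i_{Z\times Z}(\mathcal O_{\mathrm{diag}},\mathcal O_{\mathrm{graph}(\delta)})\otimes\bar K,$$
for an action which is untwisted on the summand $\delta=1$. The summand of $\delta$ vanishes for $i<\operatorname{codim}Z^\delta$. For $\delta\neq1$ this codimension is at least two, since $\Delta$ acts faithfully and symplectically. Together with (2.2), this shows that $\mathcal Q$ is simple, and has no self-extensions in negative degrees or in degree one.

Spread $\mathcal Q$ out $J_0$-equivariantly over an integral complex variety $S$, so small that all fibres have these properties. Let $\mathcal Q_0$ be a closed fibre. By cohomology and base change, its identity extends to a map from the constant family near that point, and this map is an isomorphism on a neighbourhood. So $\mathcal Q\cong\mathcal Q_0\otimes\bar K$ equivariantly for $J_0$.

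For $j\in J$, the space of $J_0$-equivariant maps $j^*\mathcal Q_0\to\mathcal Q_0$ is a complex line. The action of $j$ is a $\bar K^\times$-multiple of a generator of this line. These multiples define a continuous cocycle of $\operatorname{Gal}(K)$ with values in $\bar K^\times/\mathbb C^\times$. That group is uniquely divisible, so the cocycle is a coboundary. After rescaling our isomorphism, the whole action is defined over $\mathbb C$. By continuity it factors through a finite quotient. ∎

### 5.3. Proof of Proposition 5.2

**Lemma 5.6.** *For every gerbe $\beta$ on $\mathrm BA$ we have*
$$\frac1{|\Delta|}\sum_{\Sigma}\beta(g,u)\,z(g,u)=\frac1{|\Delta'|}\sum_{\Sigma'}\beta(g,u)\kappa(g,u)\,z'(g,u).$$

*Proof.* Replace $\tilde\Pi$ and $\tilde\Pi'$ by sufficiently large finite quotients $\tilde G$ and $\tilde G'$ over a common finite quotient $\Gamma$ of $\operatorname{Gal}(K)$. Let $\tilde G_\tau\subseteq\tilde G$ be the preimage of $\langle\tau\rangle$. Let $\mathcal D$ be the weight one part of $D^b([Z/\tilde G_\tau])$, and define $\mathcal D'$ similarly.

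The kernel $\mathcal Q_0$ defines a functor $\Phi_0\colon\mathcal D\to\mathcal D'$ over $\mathrm B\langle\tau\rangle$. It is an equivalence, because this can be checked after forgetting $\langle\tau\rangle$ and extending scalars to $\bar K$. It commutes with tensoring by characters of $\langle\tau\rangle$. As $\Gamma$ is abelian, it also intertwines conjugation by lifts of $\varphi$.

We define a motive $M$ as a summand of
$$\bigoplus_{\tilde g\mapsto\tau}\ \bigoplus_c\mathfrak h(Z^{\tilde g}_c)(-c/2),$$
where $\tilde g$ runs through the lifts of $\tau$ in $\tilde G$. It consists of the tuples which are invariant under conjugation by $\Delta$ and satisfy $v_{\zeta\tilde g}=\zeta v_{\tilde g}$ for $\zeta\in\mu_N$. The group $\Gamma$ acts on $M$.

To compute the trace of $\varphi$ on $M$ in $\mathcal R$, average over its lifts $u$. Only the indices $g$ commuting with $u$ contribute, and each contributes $z(g,u)$ times the commutator of the lifts. So this trace is the left side of the lemma. The right side is the trace on the analogous motive $M'$. It remains to find an isomorphism $M\cong M'$ commuting with $\varphi$.

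By (2.1), $\mathrm H(M)$ is the summand of $\mathrm{HH}_\bullet(\mathcal D)$ on which every character $\psi$ of $\langle\tau\rangle$ acts by $\psi(\tau)$. By Section 2.2, the equivalences $L'^{\,t}\otimes\Phi_0$ and $L^t\otimes\Phi_0^{-1}$ induce bijective correspondences between $\mathrm H(M)$ and $\mathrm H(M')$. They commute with $\varphi$.

Let $V=\mathrm H^2(\mathcal O_Z)^{\tilde G}$ and $V'=\mathrm H^2(\mathcal O_{Z'})^{\tilde G'}$ act by cup product. The class $\bar\sigma_Z\in V$ is $(r-c/2)$-Lefschetz on $Z^{\tilde g}_c$, so it is $r$-Lefschetz on $M$. The same holds for $\bar\sigma_{Z'}$ on $M'$.

The limits in Lemma 5.4 descend to $\mathbb C$ by Lemma 5.5, and they are $\Gamma$-equivariant. Take their $\Gamma$-invariant parts, map these to $\mathrm{HH}^2(\mathcal D)$ and $\mathrm{HH}^2(\mathcal D')$, and let them act on Hochschild homology. This gives the hypotheses of Proposition 3.4 for $V$ and $V'$, which provides the isomorphism. ∎

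*Proof of Proposition 5.2.* A point $\hat a\in\hat A(K)=\operatorname{Ext}^1(A,\mathbb G_m)$ defines a gerbe $\beta$ on $\mathrm BA$. Its value $\beta(g,u)$ is the Tate pairing of $A_{g,u}$ with $\hat a$. Choose an integer $m$ killing the finitely many torsors that occur, and average Lemma 5.6 over the finite group $\hat A(K)/m$.

By Lemma 2.3, exactly the pairs with trivial torsor survive. For such a pair in $\Sigma'$, the $K$-point of $\mathcal B'$ lifts to $T'$. Hence $\kappa(g,u)=1$. ∎

## 6. Computation of the motivic volumes

### 6.1. The volume of a fibre

Now let $k$ be the function field of an integral complex variety $U$. Let $K=k((\varpi))$, so that $\operatorname{Gal}(K)=\hat{\mathbb Z}\tau\times\operatorname{Gal}(k)$. For $b\in B(K)$, define $F,F',A,\Pi,\Pi'$ and $z,z'$ as in Setup 5.1. Let $\xi$ be a generator of $b^*\omega_B$.

A class in $K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$ spreads out over a dense open subset of $U$, and we can apply $\chi$ to the total space. Call two classes *equivalent* if the results agree over all sufficiently small dense open subsets.

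**Proposition 6.1.** *The volumes $\int_F|\omega/\xi|$ and $\int_{F'}|\omega'/\xi|$ are equivalent.*

*Proof.* We first construct a model of $F$. Each of the $|\Delta|$ lifts $g\in\Pi$ of $\tau$ defines twisted forms $A_g$ and $Z_g$ over the maximal unramified extension $K^{\mathrm{nr}}$. There is an étale map $A_g\times Z_g\to F_{K^{\mathrm{nr}}}$. Since $\Delta$ acts freely on $A\times Z$,
$$F(K^{\mathrm{nr}})=\Bigl(\coprod_g(A_g\times Z_g)(K^{\mathrm{nr}})\Bigr)\Big/\Delta.\tag{6.1}$$
The same holds over $k''((\varpi))$ for every algebraically closed $k''\supseteq k$.

Let $\mathcal A$ be the Néron model of $A$, and let $\mathcal G$ be the identity component of its special fibre. If $A_g$ has a point over $K^{\mathrm{nr}}$, let $\mathcal A_g$ be its Néron model, which is a torsor under $\mathcal A$. Otherwise let $\mathcal A_g$ be empty. These constructions commute with extension of the residue field [BLR, Sections 3.6 and 7.2].

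For $Z_g$ we use the standard smooth model of [Ed]; compare [DL]. It parametrizes the $g$-equivariant arcs of $Z$ in the variable $\varpi^{1/N}$, for $N$ sufficiently divisible. In coordinates which diagonalize $g$, these arcs are $z_i=\varpi^{e_i/N}w_i(\varpi)$ with $0\le e_i<N$. So the special fibre maps to $Z^g$, and its fibres over $Z_c^g$ are affine spaces of dimension $c$. There the form $\sigma_Z^r$ has order $\sum e_i/N$. This equals $c/2$, because $g$ is symplectic.

Take the disjoint union over $g$ of the products of these two models. The group $\Pi$ acts on it. The subgroup $\Delta$ acts freely, since torsion points specialize injectively. Inertia acts trivially on the quotient by $\Delta$, so this quotient descends to a smooth scheme over $k[[\varpi]]$. By (6.1) and Section 2.4 it computes the volume. With $d=\dim F$, we find
$$\int_F|\omega/\xi|=\mathbb L^{-d-\operatorname{ord}(\eta/\xi)}\sum_c\mathbb L^{c/2}\Bigl[\Bigl(\coprod_g\mathcal A_{g,\bar k}\times Z_c^g\Bigr)\Big/\Pi\Bigr].\tag{6.2}$$
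Here the order of $\eta/\xi$ is taken on $\mathcal A$. The fibres remain affine spaces after descent, since $g$ can be diagonalized over any residue field. By Lemma 4.7, the factor in front of the sum is the same for $F'$.

Choose a finite Galois extension $k'/k$ and an integer $N$, and put $\Gamma=\mathbb Z/N\times\operatorname{Gal}(k'/k)$. We take them so large that the quotient in (6.2) is a quotient of $k'$-varieties by $G=G_B\times_{\Gamma_B}\Gamma$. We also require that every geometric component of $\mathcal A_{g,\bar k}$ has a $k'$-point, and that the same conditions hold for $F'$. Spread everything out over the corresponding cover $U'\to U$.

For $u\in G$ commuting with $g$, let $n(g,u)$ be the number of components of $\mathcal A_{g,k'}$ preserved by $u$. By Lemma 2.1, each of them contributes $\chi(\mathcal G_{U'},\bar u)$, where $\bar u\in\Gamma$ is the image of $u$. Applying $\chi$ to the sum in (6.2) therefore gives
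$$\frac1{|\Gamma|}\sum_{\bar u\in\Gamma}\chi(\mathcal G_{U'},\bar u)\,\Theta(\bar u),\qquad\Theta(\bar u)=\frac1{|\Delta|}\sum_{\substack{g\mapsto\tau,\ u\mapsto\bar u\\gu=ug}}n(g,u)\,z(g,u).$$
The same formula holds for $F'$, with the same $\mathcal G$. It remains to show that $\Theta(\bar u)=\Theta'(\bar u)$.

By Section 2.5 there are a pseudo-finite field $k_1\supseteq k$ and a basis $(\tau,\varphi)$ of $\operatorname{Gal}(k_1((\varpi)))$ with $\varphi\mapsto\bar u$. The pairs in $\Theta(\bar u)$ are then the elements of $\Sigma$ in Setup 5.1 for $k_1$. The number $n(g,u)$ counts the geometrically integral components of the special fibre of the Néron model of $A_{g,u}$.

Any such component has a $k_1$-point, which lifts by Hensel's lemma. So $n(g,u)=0$ if $A_{g,u}$ is nontrivial. Otherwise $n(g,u)=|\pi_0(\mathcal A_k)(k_1)|$, and this number is the same for $F$ and $F'$. The equality now follows from Proposition 5.2. ∎

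### 6.2. Finishing the proof of Theorem 4.3

Let $\bar B$ be a smooth projective compactification of $B$, with boundary divisor $D$. Choose a smooth projective modification $\hat X\to X$ which is an isomorphism over $X^\circ$ and on which $f$ extends to $\hat f\colon\hat X\to\bar B$. As $f$ is proper, $\hat f^{-1}(B)=X^\circ$. Choose $\hat Y$ in the same way.

Let $n=\dim X$. Kontsevich's change of variables formula gives
$$[X]\,\mathbb L^{-n}=\sum_{e\ge0}\int_{\operatorname{ord}\hat f^*D=e}\mathbb L^{-\operatorname{ord}K_{\hat X/X}}\,d\mu$$
in the completed Grothendieck ring. By Section 2.1, it suffices to show for each $e$ that the terms for $X$ and $Y$ have the same image under $\chi$.

For large $N$, the term for $X$ is $\mathbb L^{-(N+1)n}$ times the class of the corresponding set of $N$-jets, weighted by $\mathbb L^{-\operatorname{ord}K_{\hat X/X}}$. This set maps to the locus in $J_N(\bar B)$ where $\operatorname{ord}_D=e$. Let $U$ be an integral subvariety of that locus, with function field $k$. By Noetherian induction, it suffices to show that the weighted fibres for $X$ and $Y$ over the generic point of $U$ are equivalent.

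Lift the generic point to an arc $\gamma\in\bar B(k[[\varpi]])$, and let $b\in B(K)$ be the resulting point. Let $\xi$ generate $\omega_{\bar B}$ along $\gamma$. By Lemma 4.2(1) there is a number $\nu\in\mathbb Q$ which is both the order of $\omega$ in $\omega_X$ at every point of $F(\bar K)$ and the order of $\omega'$ in $\omega_Y$ at every point of $F'(\bar K)$.

If $\nu\notin\mathbb Z$, there are no arcs over $\gamma$ on either side, and both fibres are empty. Otherwise, the order of $\omega$ in $\omega_{\hat X}$ equals $\nu+\operatorname{ord}K_{\hat X/X}$ on every arc over $\gamma$, and similarly for $Y$. By Lemma 2.2, the two weighted fibres are then
$$\mathbb L^{(N+1)d+\nu}\int_F|\omega/\xi|\qquad\text{and}\qquad\mathbb L^{(N+1)d+\nu}\int_{F'}|\omega'/\xi|.$$
They are equivalent by Proposition 6.1. This proves Theorem 4.3, and with it Theorems 1.3 and 1.4. ∎

## 7. Generalizations of the main theorem

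### 7.1. Poisson structures and one-forms

**Corollary 7.1.** *Let $D^b(X)\simeq D^b(Y)$. Then $\mathfrak h(X)\cong\mathfrak h(Y)$ in each of the following cases.*

1. *$X$ has a holomorphic Poisson structure which is nondegenerate at some point.*
2. *For some smooth projective variety $S$, the product $X\times S$ has a holomorphic two-form which is nondegenerate at some point.*
3. *$X$ has maximal Albanese dimension.*

*Proof.* We apply Theorem 1.4. In the first case, let $\pi$ be the Poisson structure. Take $s=\pi^{\dim X/2}\in\mathrm H^0(X,\omega_X^{-1})$ and the closed form $\sigma=\pi^{-1}$ on $X_s$.

In the second case, write the form as $\sigma+\sum\theta_i\wedge\theta_i'+\sigma'$, with unprimed forms on $X$ and primed forms on $S$. In the third case, take $\sigma=0$ and a basis $\theta_i$ of the holomorphic one-forms. In both cases the injectivity condition holds at some point. A suitable product of a power of $\sigma$ with some of the $\theta_i$ is then a nonzero section $s$ of $\omega_X$. ∎

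### 7.2. Varieties with torsion canonical bundle

The proof of Theorem 1.5 needs only Sections 2 and 3. Its first step is the one used for Enriques manifolds in [Le].

*Proof of Theorem 1.5.* The bundles $\omega_X$ and $\omega_Y$ have the same order $m$. Let $\tilde X$ and $\tilde Y$ be the canonical covers, of dimension $2r$, and let $G=\mathbb Z/m$. By [BM, Theorem 4.5], the equivalence lifts to $\tilde\Phi\colon D^b(\tilde X)\to D^b(\tilde Y)$. After changing one action by an automorphism of $G$, this lift commutes with $G$.

Apply Proposition 3.2 to $\tilde\Phi$ and its inverse, with $G$-invariant ample bundles. If $\mathrm H^2(\mathcal O_{\tilde Y})^r$ were zero, passing to the limit would give $\mathrm H^2(\mathcal O_{\tilde X})^r=0$, which is false. As $\omega_{\tilde Y}$ is trivial, $\tilde Y$ is therefore symplectic.

So both $\mathrm H^2(\mathcal O_{\tilde X})$ and $\mathrm H^2(\mathcal O_{\tilde Y})$ contain $r$-Lefschetz elements. Proposition 3.4 gives a $G$-equivariant isomorphism between the motives of $\tilde X$ and $\tilde Y$ in $\mathrm{Mot}$. Taking invariants and descending to $\mathbb Q$ as in Section 2.1 finishes the proof. ∎

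### 7.3. Epilogue

We have not proved Conjecture 1.1 for all varieties. The method needs the Albanese fibres of $F$ to be symplectic, because Proposition 3.4 reads the grading from a two-form. It therefore says nothing about strict Calabi–Yau varieties, or about general finite étale quotients of symplectic varieties. The passage from homological motives to Chow motives also remains open.
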